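\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Vb}{\bar{\mathbf{V}}}
\newcommand{\ringV}{\mathring{\mathbf{V}}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Global stability for the Euler-Nordstr\"om system]{Global Stability of the Quiet Fluid for the Euler-Nordstr\"om System with Cosmological Constant}
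\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the long-time behavior of a relativistic perfect fluid coupled to Nordstr\"om's scalar gravity with cosmological constant $\kappa^2$. Speck showed that the Cauchy problem for perturbations of an infinitely extended quiet fluid is locally well-posed. Without gravity, arbitrarily small irrotational perturbations of such a fluid can form shocks. We prove that gravity prevents this. If $\kappa$ exceeds the Jeans wave number and the background sound speed is not $1/\sqrt3$, then all small isentropic, irrotational perturbations launch global classical solutions, and these solutions scatter. The equation of state is otherwise arbitrary, and no symmetry is assumed. Below the Jeans wave number the quiet fluid is nonlinearly unstable. The proof of stability combines Morawetz energy currents with the dispersion that gravity imparts to sound waves. It requires neither a null condition nor a non-resonance condition.
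\end{abstract}
\maketitle

\section{Introduction}

It is well known that a compressible fluid in three space dimensions need not remain smooth, even when it starts arbitrarily close to a constant state. Sideris \cite{Si} proved this for the classical Euler equations. Christodoulou \cite{Ch} proved it for the relativistic Euler equations in Minkowski spacetime, and showed that small irrotational data can develop shocks. Sound waves have amplitude of order $1/t$, which is just too large to stop them from steepening.

We study the corresponding question for a self-gravitating fluid. Speck \cite{Sp} introduced the Euler-Nordstr\"om system with cosmological constant (EN$_\kappa$) as a Lorentz covariant model lying between the Euler-Poisson and Euler-Einstein systems. Its constant solutions $\Vb$ describe an infinitely extended quiet fluid. He proved that the Cauchy problem for perturbations of $\Vb$ is well-posed for a short time, and in \cite{Sp2} he justified the Newtonian limit. These results leave open what eventually happens to the perturbation. The background does not expand, there is no dissipation, and gravity is attractive, so one might expect shocks or collapse. Our main goal is to prove the following theorem, whose precise form is given in Section \ref{S:Theorems}. In it, $\bar\sigma$ is the background sound speed and $\kappa_J$ is the Jeans wave number defined in \eqref{E:Jeans}.

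\begin{quote}
\textbf{Main Theorem (Global Stability).} If $\kappa^2>\kappa_J^2$ and $\bar\sigma^2\neq1/3$, then every sufficiently small isentropic, irrotational perturbation of $\Vb$ launches a classical solution of the EN$_\kappa$ system on all of $\R^{1+3}$. This solution converges uniformly to $\Vb$ and scatters as $t\to\pm\infty$, and the physical spacetime is causally geodesically complete. If $\kappa^2<\kappa_J^2$, then $\Vb$ is nonlinearly unstable.
\end{quote}

For perturbations supported in the unit ball, which is the setting of \cite{Sp}, ``small'' means small in $H^{10}$. The condition $\bar\sigma^2\ne1/3$ cannot be dropped, since a radiation fluid does not feel Nordstr\"om gravity and does form shocks (Remark \ref{R:Sharp}).

The reason for stability is that the linear coupling to the gravitational field makes the speed of sound depend on the wavelength. That dispersion can suppress shocks was discovered for plasmas by Guo \cite{G}, and the closest earlier results are those of Guo and Pausader \cite{GP} on ion dynamics and of Guo, Ionescu, and Pausader \cite{GIP} on the two-fluid Euler-Maxwell system. Those works prove pointwise decay in time through a detailed analysis of the bilinear interactions of the linear waves; see also Deng \cite{D}.

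We proceed differently. We start from the method of Keel, Smith, and Sogge \cite{KSS}, in the quasilinear form of Metcalfe and Sogge \cite{MS}, which uses only translations, rotations, and integrated local energy estimates. For quadratic wave equations this method loses a logarithm and gives almost global existence. We show that dispersion gains a small power of the distance to the origin, and that any such gain removes the logarithm. Long gravitational waves need a separate argument, because their group velocity tends to zero. For these we use a normal form in the sense of Shatah \cite{Sh} together with a spherically averaged Strichartz estimate, a combination that we learned from the work of Z.~Guo, Lee, Nakanishi, and Wang on the Zakharov system \cite{GN,GLNW}.

The restriction to isentropic, irrotational data is essential to our proof, because entropy and vorticity are transported by the flow and do not disperse. We also do not treat the marginal case $\kappa^2=\kappa_J^2$.

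\section{Remarks on the Notation}

\subsection{Notation regarding spacetime and differential operators}
We write $(t,x)\in\R\times\R^3$, $r=|x|$, and $\jx=(1+r^2)^{1/2}$. Greek indices $\mu,\nu$ run from $0$ to $3$ and are raised and lowered with the Minkowski metric $\underline g=\mathrm{diag}(-1,1,1,1)$. Repeated Latin indices are summed from $1$ to $3$. The spatial gradient is $\nabla$, and $\partial=(\partial_t,\nabla)$. The Fourier multiplier with symbol $\fm(\xi)$ is $\fm(D)$. We call it a \emph{smooth multiplier} if $\fm\in C_c^\infty(\R^3)$.

The letter $\Gamma$ stands for any of the vectorfields $\partial_j$ and $\Omega_{ij}=x^i\partial_j-x^j\partial_i$, and $\Gamma^\alpha$ is a product of $|\alpha|$ of them. They act on arrays componentwise. They commute with radial multipliers, and $[\Gamma,\partial_j]$ is a constant linear combination of the $\partial_i$.

\subsection{Notation regarding norms}
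We set
\[
f^\sharp(x)=\Big(\frac1{4\pi}\int_{S^2}|f(r\vartheta)|^2\,d\vartheta\Big)^{1/2},\qquad
[f]_d=\sum_{|\alpha|\le d}(\Gamma^\alpha f)^\sharp,\qquad
\|f\|_{\cH^d}=\sum_{|\alpha|\le d}\|\Gamma^\alpha f\|_{L^2}.
\]
Thus $[f]_d$ is a radial \emph{function}, and $\cH^d$ is $H^d$ with added angular regularity.

The letters $R,R'$ range over $1,2,4,\dots$, and $A_R=\{R\le\jx<2R\}$. Given a time interval $I$, we abbreviate $L^p(I,L^q(A_R))$ by $L^pL^q(A_R)$ and define
\begin{align*}
\|f\|_{LE}&=\sup_R R^{-1/2}\|f\|_{L^2L^2(A_R)},&
\|f\|_{LE^*}&=\sum_R R^{1/2}\|f\|_{L^2L^2(A_R)},\\
\|f\|_{Y}^2&=\sum_R R^{1/2}\|f\|^2_{L^4L^4(A_R)},&
\|f\|_{Y^*}^2&=\sum_R R^{-1/2}\|f\|^2_{L^{4/3}L^{4/3}(A_R)},\\
\|f\|_X&=\|f\|_{L^\infty L^2}+\|f\|_{LE},&
\|f\|_Z&=\sum_R R^{3/4}\|f\|_{L^4L^\infty(A_R)}.
\end{align*}
The elementary properties of these norms are collected in the Appendix.

\subsection{Notation regarding constants}
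We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the equation of state, on $\kappa$, on $\Vb$, and on the number of derivatives. It never depends on $I$, on $R$, or on the solution.

\section{The EN$_\kappa$ Model in Context}

\subsection{The equations}
The physical metric is $g=e^{2\phi}\underline g$. The energy density $\rho$ is a smooth function of the number density $n$ and the entropy $\eta$. The pressure is $p=n\,\partial_n\rho-\rho$, and the sound speed $\sigma$ is given by $\sigma^2=\partial_np/\partial_n\rho$. Let $U$ be $e^\phi$ times the four-velocity, so that $U^\mu U_\mu=-1$ and $U^0>0$. Let $P=e^{4\phi}p$. As derived in \cite[Section 4]{Sp}, the EN$_\kappa$ system is
\begin{gather}
U^\mu\partial_\mu\eta=0,\qquad \partial_\mu(e^{3\phi}nU^\mu)=0,\label{E:EN1}\\
e^{4\phi}(\rho+p)U^\mu\partial_\mu U^\nu+(\underline g^{\mu\nu}+U^\mu U^\nu)\big(\partial_\mu P-e^{4\phi}(3p-\rho)\partial_\mu\phi\big)=0,\label{E:EN2}\\
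-\partial_t^2\phi+\Delta\phi-\kappa^2\phi=e^{4\phi}(\rho-3p).\label{E:EN3}
\end{gather}
Its unknowns form the array $\V=(\eta,P,U^1,U^2,U^3,\phi,\partial_0\phi,\dots,\partial_3\phi)$. By \cite{Sp}, data that are an $H^N$ perturbation of a quiet fluid, with $N\ge3$, launch a unique local classical solution.

\subsection{The quiet fluid}
We fix constants $\bar n,\bar\eta,\bar\phi$ with $\bar n,\bar\eta,\bar\rho,\bar p>0$ and
\[
0<\bar\sigma<1,\qquad \kappa^2\bar\phi+e^{4\bar\phi}(\bar\rho-3\bar p)=0.
\]
Then $\Vb=(\bar\eta,\bar P,0,0,0,\bar\phi,0,0,0,0)$ is a solution. We define
\begin{equation}\label{E:Jeans}
\kappa_J^2=e^{4\bar\phi}\Big(\frac{\bar\rho+\bar p}{\bar\sigma^2}+9\bar p-7\bar\rho\Big),
\end{equation}
which is allowed to be negative. For a slow, cold fluid, $\kappa_J^2\approx e^{4\bar\phi}\bar\rho/\bar\sigma^2$, the classical Jeans formula. Kiessling \cite{K} derived the Newtonian linear theory in the presence of $\kappa$. For a linear equation of state $p=\bar\sigma^2\rho$, one finds $\kappa_J^2=e^{4\bar\phi}\bar\rho\,(1-3\bar\sigma^2)^2/\bar\sigma^2$.

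\subsection{Earlier global results}
Global stability theorems for homogeneous gravitating fluids have relied on the expansion of the background, which acts as a friction. Consult \cite{BRR} for Newtonian cosmology, \cite{RS} for the Euler-Einstein system, and \cite{FOW} for fluids on linearly expanding spacetimes. For a different version of Nordstr\"om's theory, Brauer and Karp \cite{BK} obtain global solutions of the gravitational field equation on $\mathbb T^3$ near an exponentially expanding vacuum. We know of no earlier theorem on the global stability of the static state $\Vb$.

\section{Reformulation of the Irrotational System and its Linearization}

\subsection{The fluid potential}
Suppose that $\eta\equiv\bar\eta$, and let $h=(\rho+p)/n$ be the enthalpy. Near $\Vb$ we may regard $p$ as a function of $h$. Then $p'=n$, $\rho=hp'-p$, and $\sigma^2=p'/(hp'')$. With $H=e^\phi h$, we have
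\[
P=\sP(H,\phi):=e^{4\phi}p(e^{-\phi}H),\qquad \sP_H=e^{3\phi}n,\qquad \sP_\phi=e^{4\phi}(3p-\rho).
\]
Consequently \eqref{E:EN2} is equivalent to $U^\mu\big(\partial_\mu(HU_\nu)-\partial_\nu(HU_\mu)\big)=0$. It therefore holds whenever $HU_\mu=-\partial_\mu\Theta$ for a function $\Theta$. In that case $H^2=(\partial_t\Theta)^2-|\nabla\Theta|^2$, and the remaining equations are
\begin{equation}\label{E:Potential}
\partial_\mu\big(H^{-1}\sP_H\,\partial^\mu\Theta\big)=0,\qquad -\partial_t^2\phi+\Delta\phi-\kappa^2\phi+\sP_\phi=0 .
\end{equation}
The quiet fluid is $\Theta=\bar Ht$, $\phi=\bar\phi$.

\subsection{The reduced system}
Bars denote values at $\Vb$. Set
\[
q_1=\bar\sP_{HH}^{1/2}(\Theta-\bar Ht),\qquad q_2=\phi-\bar\phi,\qquad v=\partial_tq,\qquad W=(q_1,q_2,v_1,v_2).
\]
For any such array $W$ we write
\[
\cD W=(\nabla q_1,\nabla q_2,q_2,v_1,v_2),\qquad |W|_*=|\cD W|+\jx^{-1}|q_1|.
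\]
For the solution itself we put $\bu=\cD W$. The last nine components of $\V-\Vb$ and the array $\bu$ are related by a local diffeomorphism of $\R^9$ that fixes the origin.

The linearization of \eqref{E:Potential} is
\begin{gather*}
\bar\sP_{HH}\partial_t^2\dot\Theta+\bar\sP_{H\phi}\partial_t\dot\phi-\bar H^{-1}\bar\sP_H\Delta\dot\Theta=0,\\
\partial_t^2\dot\phi-\Delta\dot\phi+(\kappa^2-\bar\sP_{\phi\phi})\dot\phi-\bar\sP_{H\phi}\partial_t\dot\Theta=0,
\end{gather*}
and one computes
\[
\sP_{HH}=\frac{e^{2\phi}n}{h\sigma^2},\qquad \sP_{H\phi}=e^{3\phi}n(3-\sigma^{-2}),\qquad \sP_{\phi\phi}=e^{4\phi}(16p-7hp'+h^2p'').
\]
In particular $\bar\sP_{\phi\phi}=\kappa_J^2$. After we expand the first equation of \eqref{E:Potential} and divide by the coefficient of $\partial_t^2\Theta$, the system becomes
\begin{equation}\label{E:Second}
\begin{aligned}
\partial_t^2q_1-c^2\Delta q_1+b\,\partial_tq_2&=\gamma^{ij}(\bu)\partial_i\partial_jq_1+\gamma^j(\bu)\partial_j\partial_tq_1+Q_1(\bu),\\
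\partial_t^2q_2-\Delta q_2+m^2q_2-b\,\partial_tq_1&=Q_2(\bu),
\end{aligned}
\end{equation}
where
\begin{equation}\label{E:Parameters}
c=\bar\sigma,\qquad m^2=\kappa^2-\kappa_J^2,\qquad b=e^{2\bar\phi}(\bar\rho+\bar p)^{1/2}\,\frac{3\bar\sigma^2-1}{\bar\sigma}.
\end{equation}
The functions $\gamma^{ij}=\gamma^{ji}$, $\gamma^j$, and $Q=(Q_1,Q_2)$ are smooth near $0$, with $\gamma=O(|\bu|)$ and $Q=O(|\bu|^2)$. We shall use nothing else about them. We abbreviate \eqref{E:Second} as
\begin{equation}\label{E:First}
\partial_tW=\bL W+(0,F),\qquad F=\cG W+Q(\bu),
\end{equation}
where
\begin{align*}
\bL W&=(v_1,\ v_2,\ c^2\Delta q_1-bv_2,\ \Delta q_2-m^2q_2+bv_1),\\
\cG W&=(\gamma^{ij}\partial_i\partial_jq_1+\gamma^j\partial_jv_1,\ 0).
\end{align*}

\begin{remark}\label{R:Local}
The equations for $\bu$ become symmetric hyperbolic once $\partial_t\partial_jq_1=\partial_jv_1$ is multiplied by $c^2\delta^{ij}+\gamma^{ij}$. By the standard theory \cite{Ka,Ma}, small data $\bu(0)\in H^N$, $N\ge3$, launch a unique solution in $C^0([0,T],H^N)\cap C^1([0,T],H^{N-1})$. It can be continued as long as it stays in a fixed small ball of $H^3$. If $W(0)\in C_c^\infty$, then $W$ is smooth and compactly supported in $x$. Finally, the form of \eqref{E:Second} is invariant under $(t,q_1)\mapsto(-t,-q_1)$, so it suffices to consider $t\ge0$.
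\end{remark}

\section{The Geometry of the Linearized System}

\subsection{The dispersion relation}
Let $k=|\xi|$ and $M^2=m^2+b^2$. The eigenvalues of the symbol $\bL(\xi)$ are the numbers $i\omega$ with
\begin{equation}\label{E:Dispersion}
(\omega^2-c^2k^2)(\omega^2-k^2-m^2)=b^2\omega^2 .
\end{equation}
The two roots in $\omega^2$ are real, their product is $c^2k^2(k^2+m^2)$, and they are given by
\begin{equation}\label{E:Roots}
2\omega_\pm^2=(1+c^2)k^2+M^2\pm\big(((1-c^2)k^2+M^2)^2+4b^2c^2k^2\big)^{1/2}.
\end{equation}
\emph{Until Section \ref{SS:Instability} we assume that $m^2>0$ and $b\neq0$.} By \eqref{E:Parameters}, these are the stability hypotheses of the Main Theorem. Then $0<\omega_-<\omega_+$ for $k>0$, and $\omega_+^2\ge k^2+M^2$. The branch $\omega_-$ describes sound, whose phase speed tends to $cm/M$ as $k\to0$ and to $c$ as $k\to\infty$. The branch $\omega_+$ describes gravitational waves. Both $\omega_+$ and $\omega_-^2/k^2$ are smooth functions of $\xi$, and
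\begin{equation}\label{E:Convex}
\omega_+^2=M^2+(1+b^2c^2/M^2)k^2+O(k^4).
\end{equation}
For $\xi\ne0$, the matrix $\bL(\xi)$ is skew-adjoint with respect to the inner product $\langle\cdot,\cdot\rangle_\xi$ defined by
\[
\langle W,W\rangle_\xi=|v|^2+c^2k^2|q_1|^2+(k^2+m^2)|q_2|^2 .
\]
The associated norm is uniformly equivalent to the norm of the symbol of $\cD$ applied to $W$.

The next lemma is the only place where $b\ne0$ is used. For solutions depending on one space variable $y$, we write $\cD_1W=(\partial_yq,q_2,v)$.

\begin{lemma}\label{L:OneD}
There is a $\delta\in(0,1/4]$ such that, for all $R\ge1$, every solution of $\partial_tW=\bL W$ in one space dimension satisfies
\[
\|\cD_1W\|_{L^4([0,2R],L^\infty(\R))}\lesssim R^{1/4-\delta}\|\cD_1W(0)\|_{H^1(\R)} .
\]
\end{lemma}

\begin{proof}
We first check that neither branch is affine. For $\omega_+$ this follows from \eqref{E:Convex}. If $\omega_-$ were affine, then $\omega_-=c'k$ for some $c'>0$, and \eqref{E:Dispersion} would give
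\[
(c'^2-c^2)(c'^2-1)=0,\qquad (c^2-c'^2)m^2=b^2c'^2.
\]
The second identity forces $c'<c<1$, which contradicts the first.

The functions $\omega_+$ and $\omega_-=ck(k^2+m^2)^{1/2}/\omega_+$ are analytic on $[0,\infty)$. Since $0<c<1$, \eqref{E:Roots} shows that $\omega_\pm/k$ is analytic in $1/k$ at infinity. Hence $\omega''_\pm$ has finitely many zeros in $[0,\infty]$, all of finite order. So there are a finite set $E\ni0$ and an exponent $d\ge0$ such that, for all $K\ge1$,
\[
|\omega_\pm''(k)|\gtrsim K^{-d}\qquad\text{if }k\le K\text{ and }\dist(k,E)\ge1/K.
\]

By the spectral theorem for $\bL(\xi)$, each component of $\cD_1W$ is a sum of four terms $e^{\pm it\omega_\pm(|D|)}g$ with $\|g\|_{H^1}\lesssim\|\cD_1W(0)\|_{H^1}$. The frequencies just described form boundedly many intervals, and by Lemma \ref{L:Corput} they contribute $O(K^{d/4})\|g\|_{L^2}$. On the remaining frequencies, the $L^1$ norm of $\hat g$ is $O(K^{-1/2})\|g\|_{H^1}$, so they contribute $O(R^{1/4}K^{-1/2})\|g\|_{H^1}$. Take $K=R^{1/(d+2)}$ and $\delta=1/(2d+4)$.
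\end{proof}

\subsection{Slow and fast waves}\label{SS:Split}
By \eqref{E:Convex}, we can fix $\lambda_0\in(0,1/2)$ so that the Hessian of $\xi\mapsto\omega_+$ is positive definite on $|\xi|\le16\lambda_0$. Fix a real radial $\chi\in C_c^\infty$ that equals $1$ for $|\xi|\le\lambda_0$ and vanishes for $|\xi|\ge2\lambda_0$. An eigenvector of $\bL(\xi)$ for $i\omega_+$ is
\[
\mathbf e(\xi)=(\mathbf q,i\omega_+\mathbf q),\qquad \mathbf q=\Big(\frac{ib\,\omega_+}{\omega_+^2-c^2k^2},\,1\Big).
\]
It is smooth and radial, and $\langle\mathbf e,\mathbf e\rangle_\xi\ge M^2$. Thus the orthogonal projection $\Pi(\xi)$ onto the span of $\mathbf e$ and $\bar{\mathbf e}$ extends smoothly to $\xi=0$, and it commutes with $\bL(\xi)$. For real $W$ we define the real arrays
\begin{gather*}
W_{\rm s}=(\chi\Pi)(D)W,\qquad W_{\rm a}=(\chi(1-\Pi))(D)W,\qquad W_{\rm h}=(1-\chi(D))W,\\
W_{\rm f}=W_{\rm a}+W_{\rm h}.
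\end{gather*}
These are the \emph{slow} part, the low-frequency \emph{acoustic} part, the \emph{high}-frequency part, and the \emph{fast} part of $W$. All four operators commute with $\Gamma$, and each is bounded for the norm $\|\cD W\|_{L^2}$.

The slow part is described by one complex function:
\[
W_{\rm s}=2\re\big(\mathbf e(D)z\big),\qquad \hat z=\chi\,\frac{\langle\hat W,\mathbf e\rangle_\xi}{\langle\mathbf e,\mathbf e\rangle_\xi}.
\]
Since $q_1$ enters the inner product only through $k^2\hat q_1$, the function $z$ is a smooth multiplier applied to $\cD W$. If $W$ solves \eqref{E:First}, then
\begin{equation}\label{E:z}
\partial_tz=i\omega_+(D)z+\fm_0(D)F,
\end{equation}
where $\fm_0$ is smooth and supported in $|\xi|\le2\lambda_0$.

The two fast pieces both satisfy a condition of the form
\begin{equation}\label{E:Polar}
\|q_2-\beta v_1\|_{LE}\le C_0\|\nabla q\|_{LE},\qquad b\beta\ge0,
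\end{equation}
with constants $\beta$ and $C_0$ that do not depend on $W$. For $W_{\rm h}$, we take $\beta=0$ and apply Lemma \ref{L:Convolution} to $q_2=(1-\chi(2D))\Delta^{-1}\dv\nabla q_2$. For $W_{\rm a}$, we take $\beta=b/m^2$. Indeed, both eigenvectors for $\pm i\omega_-$ satisfy
\[
m^2q_2-bv_1=(\omega_-^2/k^2-1)\,k^2q_2,
\]
so $q_2-\beta v_1$ is a smooth multiplier applied to $\nabla q_2$.

\subsection{Energy currents}
We consider the linear system with general inhomogeneous terms $S=(G_1,G_2,F_1,F_2)$ and given real coefficients $\gamma=(\gamma^{ij},\gamma^j)$ in $\cG$:
\begin{equation}\label{E:Linear}
\partial_tW=\bL W+(0,\cG W)+S .
\end{equation}
In the lemmas below, all unknowns are smooth and are Schwartz functions of $x$, and $I=[0,T]$. The first multiplier in the next proof is the one used for wave equations in \cite{St,MS}. The point is that the coupling terms cancel exactly.

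\begin{lemma}\label{L:Morawetz}
Let $W$ be a real solution of \eqref{E:Linear} that satisfies \eqref{E:Polar}. If $\|\gamma\|_{L^\infty}+\|\gamma\|_Z+\|\partial\gamma\|_Z$ is sufficiently small, then
\[
\big\||W|_*\big\|_X\lesssim\|\cD W(0)\|_{L^2}+\big\||S|_*\big\|_{LE^*}.
\]
\end{lemma}

\begin{proof}
We write $\mathrm{Err}$ for any quantity bounded by a constant times
\[
\int_{\R^3}\Big(|W|_*|S|_*+(|\gamma|+|\partial\gamma|)|W|_*^2\Big)\,dx,
\]
and we let $\mathscr E$ be $\|\cD W(0)\|_{L^2}^2$ plus the integral of this expression over $I$.

\emph{The energy.} Integration by parts gives
\[
\frac d{dt}\int\Big(|v|^2+c^2|\nabla q_1|^2+\gamma^{ij}\partial_iq_1\partial_jq_1+|\nabla q_2|^2+m^2q_2^2\Big)dx=\mathrm{Err}.
\]
With Hardy's inequality, this yields $\||W|_*\|_{L^\infty L^2}^2\lesssim\mathscr E$.

\emph{The Morawetz current.} Let $\pi=v_1+bq_2$, so that
\[
\partial_t\pi=c^2\Delta q_1+(\cG W)_1+F_1+bG_2.
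\]
Fix $R$ and set
\[
K^j=\frac{x^j}{r+R},\qquad \cA=K^j\partial_j+\tfrac12\dv K,\qquad \varpi=\frac R{(r+R)^2}.
\]
The operator $\cA$ is skew-adjoint. Uniformly in $R$ we have $|K|\le1$, $|\nabla K|\lesssim\jx^{-1}$, and $|\nabla\dv K|\lesssim\jx^{-2}$. The matrix $\partial_iK^j$ is at least $\varpi$ times the identity, and $-\Delta\dv K=R(2r+8R)r^{-1}(r+R)^{-4}$. Therefore
\begin{equation}\label{E:Positive}
\begin{aligned}
-\int\Delta f\,\cA f&=\int\Big(\partial_iK^j\,\partial_if\,\partial_jf-\tfrac14(\Delta\dv K)f^2\Big)\\
&\ge\int\Big(\varpi|\nabla f|^2+\frac{Rf^2}{2r(r+R)^3}\Big).
\end{aligned}
\end{equation}
Now differentiate $\int(\pi\cA q_1+v_2\cA q_2)$ in time. The terms $\int v_1\cA v_1$, $\int v_2\cA v_2$, and $m^2\int q_2\cA q_2$ vanish. The coupling terms $b\int q_2\cA v_1$ and $b\int v_1\cA q_2$ cancel each other. What remains is
\[
\frac d{dt}\int(\pi\cA q_1+v_2\cA q_2)=\int\big(c^2\Delta q_1\cA q_1+\Delta q_2\cA q_2\big)+\int(\cG W)_1\cA q_1+\mathrm{Err}.
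\]
In the last integral, the terms containing $\frac12q_1\dv K$ are $\mathrm{Err}$ after one integration by parts. The term $\gamma^{ij}K^l\partial_i\partial_jq_1\,\partial_lq_1$ is $\mathrm{Err}$ after two, because $\gamma^{ij}$ is symmetric. For the remaining term we use the identity
\begin{align*}
2\partial_jv_1\,\partial_lq_1={}&\partial_t(\partial_jq_1\partial_lq_1)+\partial_j(v_1\partial_lq_1)-\partial_l(v_1\partial_jq_1)\\
&-\partial_jG_1\partial_lq_1-\partial_jq_1\partial_lG_1 .
\end{align*}
It shows that
\[
\int(\cG W)_1\cA q_1=\frac12\frac d{dt}\int\gamma^jK^l\partial_jq_1\partial_lq_1+\mathrm{Err}.
\]
We integrate in time, bound the boundary terms by the energy, apply \eqref{E:Positive}, and take the supremum over $R$. The result is
\begin{equation}\label{E:Gradient}
\|\nabla q\|_{LE}^2+\|\jx^{-1}q\|_{LE}^2\lesssim\mathscr E.
\end{equation}

\emph{The remaining components.} By dyadic summation, $\|f\|_{LE}^2$ is comparable to $\sup_R\iint\varpi f^2$. Also $\varpi\lesssim\jx^{-1}$ and $|\nabla\varpi|\lesssim\jx^{-1}\varpi$. We compute
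\begin{align*}
\frac d{dt}\int\varpi q_1\pi&=\int\varpi v_1\pi-c^2\int\nabla(\varpi q_1)\cdot\nabla q_1+\mathrm{Err},\\
\frac d{dt}\int\varpi q_2v_2&=\int\varpi(v_2^2-m^2q_2^2+bq_2v_1)-\int\nabla(\varpi q_2)\cdot\nabla q_2+\mathrm{Err}.
\end{align*}
The time integrals of the gradient terms are $O(\mathscr E)$ by \eqref{E:Gradient}. Since $b\beta\ge0$,
\[
v_1\pi=(1+b\beta)v_1^2+bv_1(q_2-\beta v_1)\ge\tfrac12v_1^2-\tfrac12b^2(q_2-\beta v_1)^2.
\]
So the first identity and \eqref{E:Polar} give $\|v_1\|_{LE}^2\lesssim\mathscr E$. Then \eqref{E:Polar} gives the same bound for $q_2$, and the second identity gives it for $v_2$.

Altogether $\||W|_*\|_X^2\lesssim\mathscr E$. By Lemma \ref{L:Holder},
\[
\mathscr E\lesssim\|\cD W(0)\|_{L^2}^2+\big\||W|_*\big\|_X\big\||S|_*\big\|_{LE^*}+(\|\gamma\|_Z+\|\partial\gamma\|_Z)\big\||W|_*\big\|_X^2 ,
\]
and the lemma follows.
\end{proof}

\section{Assumptions on the Initial Data}\label{S:Data}

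We call initial data $\ringV$ \emph{isentropic and irrotational} if their last three components are the spatial derivatives of $\mathring\phi$ and
\[
\mathring\eta\equiv\bar\eta,\qquad \partial_i(\mathring H\mathring U_j)=\partial_j(\mathring H\mathring U_i)\quad(1\le i,j\le3).
\]
We fix an integer $N\ge10$ and measure the size of the data by
\[
\epsilon=\|\ringV-\Vb\|_{\cH^N}.
\]
If $\ringV=\Vb$ outside the unit ball, then $\epsilon$ is comparable to $\|\ringV-\Vb\|_{H^N}$. Compact support is not required, however.

Such data determine data for \eqref{E:Second} through $\nabla\Theta=-\mathring H(\mathring U_1,\mathring U_2,\mathring U_3)$, $\partial_t\Theta=\mathring H\mathring U^0$, and the normalization $q_1(0)\in L^6$. By Lemma \ref{L:Moser}, $\|\bu(0)\|_{\cH^N}$ is comparable to $\epsilon$ when $\epsilon$ is small. The solution of \eqref{E:Second} yields a solution of \eqref{E:EN1}--\eqref{E:EN3} with data $\ringV$. By the uniqueness theorem of \cite{Sp}, there is no other.

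\section{The Stability and Instability Theorems}\label{S:Theorems}

\begin{theorem}[\textbf{Global Existence and Scattering}]\label{T:Global}
Assume that $\kappa^2>\kappa_J^2$ and $\bar\sigma^2\ne1/3$, and let $N\ge10$. There exist $\epsilon_0,C>0$ such that all isentropic, irrotational data with $\epsilon\le\epsilon_0$ launch a unique classical solution of the EN$_\kappa$ system on $\R^{1+3}$. It satisfies $\V-\Vb\in C^0(\R,H^N)\cap C^1(\R,H^{N-1})$ and
\[
\sup_{t\in\R}\|\V(t)-\Vb\|_{\cH^N}+\|\V-\Vb\|_{L^4(\R,W^{1,\infty})}\le C\epsilon .
\]
Furthermore, $\|\V(t)-\Vb\|_{L^\infty}\to0$ as $|t|\to\infty$, and there are solutions $W^\pm$ of the linearized system $\partial_tW^\pm=\bL W^\pm$ such that
\[
\lim_{t\to\pm\infty}\|\cD W(t)-\cD W^\pm(t)\|_{H^{N-1}}=0 .
\]
\end{theorem}

\begin{corollary}
For these solutions, $(\R^{1+3},e^{2\phi}\underline g)$ is causally geodesically complete.
\end{corollary}

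\begin{proof}
Let $\xi$ be the covector tangent to a causal geodesic with affine parameter $\tau$. Normalize it so that $g^{-1}(\xi,\xi)=-\iota$ with $\iota\in\{0,1\}$. Hamilton's equations give $d(\xi_0^2)/dt=\iota\,\partial_te^{2\phi}$ and $|d\tau/dt|=e^{2\phi}/|\xi_0|$. Since $\phi$ and $\partial_t\phi$ are bounded, $\xi_0^2\lesssim1+|t|$ along the geodesic. It therefore exists for all $t$, and $\tau$ is unbounded in both directions.
\end{proof}

\begin{theorem}[\textbf{Nonlinear Jeans Instability}]\label{T:Jeans}
Assume that $\kappa^2<\kappa_J^2$. There exist $\epsilon_*>0$, times $T_i$, and smooth isentropic, irrotational data $\ringV_i$ with the following properties. The data equal $\Vb$ outside the unit ball and converge to $\Vb$ in $C^\infty$. The solutions $\V_i$ exist on $[0,T_i]$, and
\[
\|\V_i(T_i)-\Vb\|_{L^2}\ge\epsilon_*,\qquad T_i\lesssim\big|\log\|\ringV_i-\Vb\|_{L^2}\big| .
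\]
\end{theorem}

\begin{remark}\label{R:Sharp}
For the radiation fluid $p=\rho/3$, the function $\sP$ is a constant multiple of $H^4$, and $\kappa_J=0$. The first equation in \eqref{E:Potential} is then the irrotational relativistic Euler equation in Minkowski spacetime. By \cite{Ch}, it has arbitrarily small smooth data that form shocks. So the hypothesis $\bar\sigma^2\neq1/3$ cannot be removed from Theorem \ref{T:Global}. It holds automatically for the polytropes considered in \cite{Sp} whenever their adiabatic exponent is at most $4/3$.
\end{remark}

\subsection{A discussion of the structure of the proof}
By Lemma \ref{L:Morawetz}, fast waves are controlled in $X$ provided that the coefficients lie in $Z$ and the inhomogeneous terms lie in $LE^*$. A wave without dispersion crosses $A_R$ in time $R$ with amplitude $1/R$. Every term in the sum defining its $Z$ norm is then of size one, and the sum diverges. With dispersion, the terms are $O(R^{-\delta})$. This is the content of the first lemma below. It loses derivatives, but $Z$ bounds are needed only at low order.

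\begin{lemma}\label{L:Fast}
If $\partial_tW=\bL W+S$, then
\[
\|(\cD W)^\sharp\|_Z\lesssim\sum_{|\alpha|\le2}\Big(\big\||\Gamma^\alpha W|_*\big\|_X+\big\||\Gamma^\alpha S|_*\big\|_{LE^*}\Big).
\]
\end{lemma}

Slow waves need not belong to $LE$, although their gradients do. They are controlled by the second lemma, which loses no angular derivatives and can therefore be used at top order.

\begin{lemma}\label{L:Slow}
Suppose that $\partial_t\zeta=i\omega_+(D)\zeta+G$ and that $\hat\zeta$ is supported in $|\xi|\le2\lambda_0$. Then
\[
\|\zeta\|_{L^\infty L^2}+\|\zeta^\sharp\|_Y+\|\zeta^\sharp\|_Z+\|\nabla\zeta\|_{LE}\lesssim\|\zeta(0)\|_{L^2}+\|G^\sharp\|_{Y^*}.
\]
\end{lemma}

Every quadratic term will be shown to lie in $LE^*$, and every one that contains a fast factor also lies in $Y^*$. What is left is the production of a slow wave by two slow waves. All three oscillate with time frequencies close to $\pm M$, so a pointwise change of variables removes this interaction. We postpone the proofs of the two lemmas to Section \ref{SS:Lemmas}.

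\subsection{Proof of Theorem \ref{T:Global}}

\subsubsection{The uniform estimate}
Let $W$ solve \eqref{E:First} on $I=[0,T]$ with $W(0)\in C_c^\infty$. Write $\bu_{\rm f}=\cD W_{\rm f}$ and $\bu_{\rm s}=\cD W_{\rm s}$, and set
\begin{align*}
\cN=\cN(T)={}&\|[\bu_{\rm f}]_N\|_X+\|[\bu_{\rm f}]_{N-3}\|_Z\\
&+\|[z]_N\|_{L^\infty L^2}+\|[z]_N\|_Y+\|[z]_N\|_Z+\|[\nabla z]_N\|_{LE}.
\end{align*}

\begin{proposition}\label{P:Uniform}
There is an $\epsilon_1>0$, independent of $T$, such that $\cN\le\epsilon_1$ implies $\cN\lesssim\epsilon+\cN^2$.
\end{proposition}

\begin{proof}
We use Lemma \ref{L:Convolution} for smooth multipliers without further comment.

\emph{Step 1: Majorants.} We have $\bu_{\rm s}=2\re(\mathbf d(D)z)$ for a smooth symbol $\mathbf d$. Put $\mathbf d_0=\mathbf d(0)$ and
\[
\mathbf f=\bu-2\re(\mathbf d_0z).
\]
Then $\mathbf f-\bu_{\rm f}$ and $\nabla\bu_{\rm s}$ are real parts of smooth multipliers applied to $\nabla z$. Define the radial functions
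\[
a=[\bu]_{N-3}+[z]_{N-3},\qquad s=[z]_N,\qquad w=[\bu_{\rm f}]_N+[\mathbf f]_N+[\nabla z]_N+[\nabla\bu_{\rm s}]_N .
\]
Sobolev embedding and the inequality $\|f\|_Y^2\lesssim\|f\|_X\|f\|_Z$ give
\begin{equation}\label{E:Majorants}
\|a\|_{L^\infty}+\|a\|_Y+\|a\|_Z+\|s\|_Y+\|w\|_X\lesssim\cN .
\end{equation}
Pointwise, we have
\begin{gather*}
[\bu]_N\lesssim w+s,\qquad[\nabla\bu]_{N-1}\lesssim w,\qquad[\mathbf f]_{N-3}+[\nabla\bu]_{N-4}\lesssim\min(a,w),\\
|\gamma(\bu)|+|\partial(\gamma(\bu))|\lesssim|\bu|+|\nabla\bu|\lesssim a,
\end{gather*}
where the equations were used to express $\partial_t\bu$. Let
\[
\mathfrak e=aw+\min(a,w)s+a^2(w+s).
\]
Lemma \ref{L:Holder} and \eqref{E:Majorants} imply that
\begin{equation}\label{E:Products}
\|a(w+s)\|_{LE^*}+\|\mathfrak e\|_{LE^*}+\|\mathfrak e\|_{Y^*}\lesssim\cN^2 .
\end{equation}
For the cubic term in $Y^*$, we have used $\|a^2(w+s)\|_{Y^*}\le\|a\|_Y\|a(w+s)\|_{LE^*}$.

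\emph{Step 2: The nonlinearity.} Let $Q^{(2)}$ be the quadratic Taylor polynomial of $Q$, and define constant vectors $B_1,B_2,B_3$ by
\[
B(z):=Q^{(2)}\big(2\re(\mathbf d_0z)\big)=B_1z^2+B_2|z|^2+B_3\bar z^2 .
\]
Then $[B(z)]_N\lesssim as$. We claim that for $|\alpha|\le N$,
\begin{equation}\label{E:Structure}
\Gamma^\alpha F=\cG\Gamma^\alpha W+\Gamma^\alpha B(z)+\mathcal R_\alpha,\qquad \mathcal R_\alpha^\sharp\lesssim\mathfrak e ,
\end{equation}
where the coefficients of $\cG$ are always $\gamma(\bu)$.

Indeed, $\Gamma^\alpha\cG W-\cG\Gamma^\alpha W$ is a sum of terms $\Gamma^{\alpha'}(\gamma(\bu))\,\Gamma^{\alpha''}\nabla\bu$ with $|\alpha'|+|\alpha''|\le N$ and $|\alpha''|\le N-1$. We apply Lemma \ref{L:Moser}. If $|\alpha'|\le N-5$, the first factor is pointwise $O(a)$, and the term contributes $O(aw)$. Otherwise $|\alpha''|\le4$, and the second factor is pointwise bounded by a constant times $[\nabla\bu]_6\lesssim\min(a,w)$. The term then contributes $O(\min(a,w)(w+s))$. Next, $Q^{(2)}(\bu)-B(z)$ is bilinear in $\mathbf f$ and $2\bu-\mathbf f$, so it contributes $O(aw+\min(a,w)(w+s))$. Finally $[Q(\bu)-Q^{(2)}(\bu)]_N\lesssim a^2(w+s)$. This proves \eqref{E:Structure}.

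The term $\cG\Gamma^\alpha W$ has one derivative too many when $|\alpha|=N$, but a smooth multiplier absorbs it. To see this, note that $(\cG\Gamma^\alpha W_{\rm s})^\sharp\lesssim aw$, while
\[
\cG\Gamma^\alpha W_{\rm f}=\partial_jE^j+E^0,\qquad (E^j)^\sharp+(E^0)^\sharp\lesssim aw.
\]
Also $[F]_{N-1}\lesssim a(w+s)$. So for each smooth multiplier $\fm(D)$, \eqref{E:Products} gives
\begin{equation}\label{E:Sources}
\|[F]_{N-1}\|_{LE^*}+\|[\fm(D)F]_N\|_{LE^*}+\|[\fm(D)(F-B(z))]_N\|_{Y^*}\lesssim\cN^2 .
\end{equation}

\emph{Step 3: The fast part.} Let $|\alpha|\le N$. By \eqref{E:Structure}, $\Gamma^\alpha W_{\rm h}$ solves \eqref{E:Linear} with $\gamma=\gamma(\bu)$ and
\[
S=\big(0,\ \cG\chi(D)\Gamma^\alpha W+\Gamma^\alpha B(z)+\mathcal R_\alpha-\chi(D)\Gamma^\alpha F\big).
\]
We have $(\cG\chi(D)\Gamma^\alpha W)^\sharp\lesssim a\,(\Phi*w+\Phi*s)$ with $\Phi$ as in Lemma \ref{L:Convolution}. Together with \eqref{E:Products} and \eqref{E:Sources}, this gives $\||S|_*\|_{LE^*}\lesssim\cN^2$.

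The array $\Gamma^\alpha W_{\rm a}$ solves \eqref{E:Linear} with $\gamma=0$ and $S=(\chi(1-\Pi))(D)(0,\Gamma^\alpha F)$. By \eqref{E:Sources}, this $S$ obeys the same bound. Both arrays satisfy \eqref{E:Polar}. If $\epsilon_1$ is small, Lemma \ref{L:Morawetz} therefore yields
\begin{equation}\label{E:FastX}
\sum_{|\alpha|\le N}\big\||\Gamma^\alpha W_{\rm f}|_*\big\|_X\lesssim\epsilon+\cN^2 .
\end{equation}
Next we use the constant coefficient equation
\[
\partial_tW_{\rm f}=\bL W_{\rm f}+(0,F)-(\chi\Pi)(D)(0,F).
\]
Apply Lemma \ref{L:Fast} to $\Gamma^\alpha W_{\rm f}$ with $|\alpha|\le N-3$. At most $N-1$ vectorfields fall on $F$, so \eqref{E:Sources} and \eqref{E:FastX} give $\|[\bu_{\rm f}]_{N-3}\|_Z\lesssim\epsilon+\cN^2$.

\emph{Step 4: The slow part.} The symbol $\omega_+-M$ vanishes at $\xi=0$. On functions with frequencies in $|\xi|\le2\lambda_0$, it therefore acts as a smooth multiplier composed with $\nabla$. By \eqref{E:z} and \eqref{E:Sources}, the function $z'=\partial_tz-iMz$ satisfies $\|[z']_N\|_{LE}\lesssim\cN$. Define
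\[
\widetilde B=\frac1{iM}\Big(B_1z^2-B_2|z|^2-\frac13B_3\bar z^2\Big),\qquad \zeta=z-\fm_0(D)\widetilde B .
\]
Then $(\partial_t-iM)\widetilde B=B(z)+B'$, where $B'$ is bilinear in $(z,\bar z)$ and $(z',\bar z')$. Hence
\begin{equation}\label{E:zeta}
\partial_t\zeta-i\omega_+(D)\zeta=\fm_0(D)\big(F-B(z)-B'\big)+i(\omega_+(D)-M)\fm_0(D)\widetilde B .
\end{equation}
The last term is a smooth multiplier applied to $\nabla\widetilde B$. We have $[B']_N\lesssim s[z']_N$ and $[\nabla\widetilde B]_N\lesssim sw$, and both products are $O(\cN^2)$ in $Y^*$ by Lemma \ref{L:Holder}. With \eqref{E:Sources}, this shows that $[\,\cdot\,]_N$ of the right-hand side of \eqref{E:zeta} is $O(\cN^2)$ in $Y^*$.

Finally, $[\widetilde B]_N\lesssim as\lesssim\cN s$. So $[z-\zeta]_N$ is $O(\cN^2)$ in $L^\infty L^2$, $Y$, and $Z$, and $[\nabla(z-\zeta)]_N$ is $O(\cN^2)$ in $LE^*\subset LE$. Lemma \ref{L:Slow}, applied to each $\Gamma^\alpha\zeta$, now bounds the last four terms of $\cN$ by $C(\epsilon+\cN^2)$.
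\end{proof}

\subsubsection{Global existence}
Suppose first that $W(0)\in C_c^\infty$. Then $\cN(T)$ is finite and continuous in $T$, and $\cN(0)\lesssim\epsilon$. If $\epsilon_0$ is small, Proposition \ref{P:Uniform} and a continuity argument give $\cN(T)\lesssim\epsilon$ throughout the interval of existence. Since $\|\bu\|_{L^\infty\cH^N}\lesssim\cN$, Remark \ref{R:Local} shows that the solution is global. Moreover $\|\bu\|_{L^4W^{1,\infty}}\lesssim\|a\|_Z\lesssim\epsilon$.

For general data, radial cutoffs, radial mollifiers, and Hardy's inequality produce $W^{(i)}(0)\in C_c^\infty$ with $\cD W^{(i)}(0)\to\bu(0)$ in $\cH^N$. The corresponding solutions are global and uniformly bounded in $\cH^N$. By the $L^2$ energy estimate for differences and interpolation, they converge in $C^0([0,T],H^{N-1})$ for every $T$. The limit coincides with the local solution of Remark \ref{R:Local}, which is therefore global. The uniform bounds pass to the limit by weak lower semicontinuity, and they transfer from $\bu$ to $\V-\Vb$ by Lemma \ref{L:Moser}.

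\subsubsection{Asymptotic behavior}
The functions $\bu$ and $z$ belong to $L^4L^\infty$ and have bounded time derivatives. Hence they tend to zero uniformly as $t\to\infty$.

By Fatou's lemma, on $[0,\infty)$ we have $F\in LE^*$, and the spherical average $(\cdot)^\sharp$ of the right-hand side of \eqref{E:zeta} lies in $Y^*$. The corresponding norms on $[t_1,\infty)$ tend to zero as $t_1\to\infty$. Apply Lemma \ref{L:Morawetz}, with $\gamma=0$ and initial time $t_1$, to $W_{\rm h}(t)-e^{(t-t_1)\bL}W_{\rm h}(t_1)$ and to the analogous difference for $W_{\rm a}$. Apply Lemma \ref{L:Slow} to $\zeta(t)-e^{i(t-t_1)\omega_+(D)}\zeta(t_1)$. These constant coefficient Duhamel estimates extend to rough inhomogeneous terms by density.

We conclude that $\cD e^{-t\bL}W_{\rm f}(t)$ and $e^{-it\omega_+(D)}\zeta(t)$ are Cauchy in $L^2$ as $t\to\infty$. Also $\|z-\zeta\|_{L^2}\lesssim\|z\|_{L^\infty}\|z\|_{L^2}\to0$. Thus $\cD e^{-t\bL}W(t)$ converges in $L^2$. It is bounded in $H^N$, so it converges in $H^{N-1}$. This completes the proof of Theorem \ref{T:Global}. \qed

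\subsection{Proofs of Lemma \ref{L:Fast} and Lemma \ref{L:Slow}}\label{SS:Lemmas}

\begin{proof}[Proof of Lemma \ref{L:Fast}]
Let $\mathscr M$ denote the right-hand side of the claimed inequality. It suffices to show that
\begin{equation}\label{E:FastGoal}
\|(\cD W)^\sharp\|_{L^4L^\infty(A_R)}\lesssim R^{-3/4-\delta}\mathscr M .
\end{equation}
For $R\le2$ this follows from Sobolev embedding and \eqref{E:L4L2}. Let $R\ge4$. Choose a cutoff $\psi(r)$ that equals $1$ on $A_R$, is supported in $\widetilde A=\{R/4\le r\le4R\}$, and satisfies $|\psi^{(j)}|\lesssim R^{-j}$. For $\vartheta\in S^2$, put
\[
\widetilde W(t,r,\vartheta)=\psi(r)\,r\,W(t,r\vartheta),
\]
and extend it by zero to $r\in\R$. Recall that $r\Delta q=\partial_r^2(rq)+r^{-1}\Delta_\vartheta q$. So for each $\vartheta$, $\widetilde W$ solves the one-dimensional system with the inhomogeneous term
\[
\widetilde S=\psi rS+(0,0,c^2\mathcal E_1,\mathcal E_2),\qquad \mathcal E=\psi r^{-1}\Delta_\vartheta q-2\psi'\partial_r(rq)-\psi''rq .
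\]
Define
\[
y(t)=\sum_{|\alpha|\le2}\big\||\Gamma^\alpha W|_*\big\|_{L^2(\widetilde A)},\qquad
\tilde y(t)=\sum_{|\alpha|\le2}\big\||\Gamma^\alpha S|_*\big\|_{L^2(\widetilde A)}+R^{-1}y(t).
\]
Since $\Delta_\vartheta=\sum_{i<j}\Omega_{ij}^2$ and $|\Omega f|\le r|\nabla f|$, we have
\[
\|\cD_1\widetilde W\|_{L^2_\vartheta H^1_r}\lesssim y,\qquad\|\cD_1\widetilde S\|_{L^2_\vartheta H^1_r}\lesssim\tilde y .
\]
By the definition of the norms,
\[
\|y\|_{L^\infty}+R^{-1/2}\|y\|_{L^2}+R^{1/2}\|\tilde y\|_{L^2}\lesssim\mathscr M.
\]

Let $J\subset I$ be an interval of length at most $2R$. We apply Lemma \ref{L:OneD} and Duhamel's principle from an arbitrary time in $J$, and then take the $L^2_\vartheta$ norm. Minkowski's inequality gives
\[
\|\cD_1\widetilde W\|_{L^4(J)L^\infty_rL^2_\vartheta}\lesssim R^{1/4-\delta}\Big(\inf_Jy+R^{1/2}\|\tilde y\|_{L^2(J)}\Big).
\]
If $T\le R$, take $J=I$. Otherwise, divide $I$ into intervals with lengths in $[R,2R]$, use $\inf_Jy\le R^{-1/2}\|y\|_{L^2(J)}$, and sum over $J$ using $\ell^2\subset\ell^4$. In both cases,
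\begin{equation}\label{E:Reduced}
\|\cD_1\widetilde W\|_{L^4(I)L^\infty_rL^2_\vartheta}\lesssim R^{1/4-\delta}\mathscr M .
\end{equation}

On $A_R$ we have $r|\cD W|\lesssim|\cD_1\widetilde W|+|q|+\sum|\Omega_{ij}q|$. The Sobolev inequality in the variable $r$ gives
\[
\sup_{A_R}\Big(q^\sharp+\sum(\Omega_{ij}q)^\sharp\Big)\lesssim R^{-1/2}y(t),
\]
and $\|R^{-1/2}y\|_{L^4}\lesssim R^{-1/4}\mathscr M$. Together with \eqref{E:Reduced}, this proves \eqref{E:FastGoal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Slow}]
Let $\lambda$ range over $2\lambda_0,\lambda_0,\lambda_0/2,\dots$. For a radial function $\varphi\in C_c^\infty(\{1/4<|\xi|<4\})$, put $\mathcal U_\lambda(t)=e^{it\omega_+(D)}\varphi(D/\lambda)$. Let $\theta(y)=\min(y,1/y)^{1/16}$. We first prove that, for $\|g\|_{L^2}=1$,
\begin{align}
\|\mathcal U_\lambda g\|_{L^2L^2(A_R)}&\lesssim(R/\lambda)^{1/2},\label{E:Sa}\\
R^{3/4}\|(\mathcal U_\lambda g)^\sharp\|_{L^4L^\infty(A_R)}&\lesssim\lambda^{1/4}\theta(R\lambda)^2,\label{E:Sb}\\
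R^{1/4}\|(\mathcal U_\lambda g)^\sharp\|_{L^4L^4(A_R)}&\lesssim\theta(R\lambda).\label{E:Sc}
\end{align}
By \eqref{E:Sa} and conservation of the $L^2$ norm, $\|\mathcal U_\lambda g\|_{L^4L^2(A_R)}\lesssim(R/\lambda)^{1/4}$. So \eqref{E:Sc} follows from \eqref{E:Sa} and \eqref{E:Sb} by H\"older's inequality.

\emph{Step 1: Rescaling.} Let $\omega(\xi)=\lambda^{-2}(\omega_+(\lambda\xi)-M)$. On $|\xi|\le8$ this radial function is uniformly convex and its derivatives are bounded, uniformly in $\lambda$. We have
\[
\mathcal U_\lambda g=e^{iMt}\lambda^{3/2}f(\lambda^2t,\lambda x),\qquad f=e^{it\omega(D)}\varphi(D)g_1,\qquad\|g_1\|_{L^2}=1.
\]
Thus \eqref{E:Sa} and \eqref{E:Sb} follow from the three estimates
\begin{gather}
\|f\|_{L^2(\R\times\{r\le\varrho\})}\lesssim\varrho^{1/2}\quad(\varrho>0),\qquad\|f\|_{L^4L^\infty}\lesssim1,\label{E:Unit1}\\
\|f^\sharp\|_{L^4L^\infty(\{\varrho/2\le r\le2\varrho\})}\lesssim\varrho^{-7/8}\quad(\varrho\text{ large}).\label{E:Unit2}
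\end{gather}
For the first, which is the usual local smoothing estimate \cite{KPV}, split $\varphi$ into pieces on which some $\xi_j$ has a fixed sign and $|\xi_j|\ge1/8$. On such a piece $|\partial_j\omega|\gtrsim1$. The change of variables $\xi_j\mapsto\omega$ and Plancherel's theorem bound its $L^2$ norm on each hyperplane $\{x^j=\text{const}\}$ of spacetime. Now integrate over $|x^j|\le\varrho$.

Fix a radial $\tilde\varphi\in C_c^\infty(\{|\xi|<8\})$ that equals $1$ on the support of $\varphi$, and write $x=(x^1,x')$. Since $\partial_1^2\omega\gtrsim1$, we may apply Lemma \ref{L:Corput} for each fixed $\xi'$. Minkowski's inequality and Plancherel's theorem then give
\begin{equation}\label{E:Slab}
\|e^{it\omega(D)}\tilde\varphi(D)g\|_{L^4_tL^\infty_{x^1}L^2_{x'}}\lesssim\|g\|_{L^2}.
\end{equation}
Bernstein's inequality in $x'$ yields the second estimate in \eqref{E:Unit1}. By rotational invariance, \eqref{E:Slab} holds with any direction in place of $x^1$.

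\emph{Step 2: Proof of \eqref{E:Unit2}.} We use that spheres of radius $\varrho$ are essentially flat on the scale $\ell=\varrho^{1/2}$. Let $\Sigma_y=\{y\le|x|\le y+1\}$. For $y\ge1$, the trace inequality gives
\[
y\,f^\sharp|_{r=y}\lesssim\|f\|_{L^2(\Sigma_y)}+\|\nabla f\|_{L^2(\Sigma_y)}.
\]
The function $\nabla f$ has the same form as $f$. It therefore suffices to prove that
\begin{equation}\label{E:Shell}
\int_\R\ \sup_{\varrho/2\le y\le2\varrho}\|f(t)\|_{L^2(\Sigma_y)}^4\,dt\lesssim\varrho^{1/2}.
\end{equation}
Tile $\R^3$ by cubes of side $\ell$, and let $\mathscr C$ be the set of those that meet $\{\varrho/2\le|x|\le3\varrho\}$. If $\mathsf Q\in\mathscr C$ has its center in the direction of the unit vector $e$, then $\big||x|-x\cdot e\big|\lesssim\ell^2/\varrho=1$ on $\mathsf Q$. So $\mathsf Q\cap\Sigma_y$ lies in a slab of bounded width orthogonal to $e$. Put
\[
n_{\mathsf Q}(t)=\sup_y\|f(t)\|_{L^2(\mathsf Q\cap\Sigma_y)}.
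\]
The integrand in \eqref{E:Shell} is at most $(\sum_{\mathsf Q\in\mathscr C}n_{\mathsf Q}^2)^2$.

Let $J$ be a time interval of length $\ell$, and let $t_0\in J$. Summing over all cubes $\mathsf Q'$ of the tiling, write
\[
f(t)=\sum_{\mathsf Q'}e^{i(t-t_0)\omega(D)}\tilde\varphi(D)\big(1_{\mathsf Q'}f(t_0)\big).
\]
By \eqref{E:Slab}, each term contributes at most $C\|f(t_0)\|_{L^2(\mathsf Q')}$ to $\|n_{\mathsf Q}\|_{L^4(J)}$. For $t\in J$, integration by parts shows that the kernel of the operator is $O(|x|^{-20})$ when $|x|\ge C\ell$. Hence
\[
\|n_{\mathsf Q}\|_{L^4(J)}\lesssim\sum_{\mathsf Q'}\big(1+\ell^{-1}\dist(\mathsf Q,\mathsf Q')\big)^{-20}\|f(t_0)\|_{L^2(\mathsf Q')} .
\]
The Minkowski and Cauchy-Schwarz inequalities now give
\[
\Big\|\sum_{\mathsf Q\in\mathscr C}n_{\mathsf Q}^2\Big\|_{L^2(J)}\le\sum_{\mathsf Q\in\mathscr C}\|n_{\mathsf Q}\|^2_{L^4(J)}\lesssim\int\langle x/\varrho\rangle^{-2}|f(t_0)|^2\,dx=:E(t_0).
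\]
We have $E\lesssim1$, and $\int_\R E\,dt\lesssim\varrho$ by \eqref{E:Unit1}. Square the last display, average over $t_0\in J$, and sum over a partition of $\R$ into such intervals. The left-hand side of \eqref{E:Shell} is then bounded by $C\ell^{-1}\int E\,dt\lesssim\varrho^{1/2}$, as claimed.

\emph{Step 3: The inhomogeneous estimate.} Choose $\varphi$ supported in $1/2\le|\xi|\le2$ so that $\zeta=\sum_\lambda\zeta_\lambda$, where $\zeta_\lambda=\varphi(D/\lambda)\zeta$. Choose a real radial $\varphi_1\in C_c^\infty(\{1/4<|\xi|<4\})$ that equals $1$ on the support of $\varphi$. Let
\[
G_{R'}=R'^{-1/4}\|G^\sharp\|_{L^{4/3}L^{4/3}(A_{R'})}.
\]
Since $|\int f_1f_2|\le\int f_1^\sharp f_2^\sharp$, the dual of \eqref{E:Sc} for $\varphi_1$ reads
\[
\Big\|\int_Ie^{-it\omega_+(D)}\varphi_1(D/\lambda)\big(1_{A_{R'}}G(t)\big)\,dt\Big\|_{L^2}\lesssim\theta(R'\lambda)\,G_{R'}.
\]
We compose this with \eqref{E:Sa}--\eqref{E:Sc}, and with the $L^2$ bound for $\mathcal U_\lambda(t)$. The time exponents $2$, $4$, and $\infty$ all exceed $4/3$. So for each $R$, $R'$, and $\lambda$, Lemma \ref{L:CK} gives the same bounds for the Duhamel integral. Define
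\[
a_\lambda=\|\varphi_1(D/\lambda)\zeta(0)\|_{L^2}+\sum_{R'}\theta(R'\lambda)G_{R'} .
\]
After summation in $R'$, we obtain
\begin{gather*}
\|\zeta_\lambda\|_{L^\infty L^2}\lesssim a_\lambda,\qquad\|\nabla\zeta_\lambda\|_{LE}\lesssim\lambda^{1/2}a_\lambda,\\
R^{1/4}\|\zeta_\lambda^\sharp\|_{L^4L^4(A_R)}\lesssim\theta(R\lambda)a_\lambda,\qquad R^{3/4}\|\zeta_\lambda^\sharp\|_{L^4L^\infty(A_R)}\lesssim\lambda^{1/4}\theta(R\lambda)a_\lambda .
\end{gather*}
The matrix $\theta(R\lambda)$ has bounded row and column sums, so it is bounded on $\ell^2$ by Schur's test. In particular $\|(a_\lambda)\|_{\ell^2}\lesssim\|\zeta(0)\|_{L^2}+\|G^\sharp\|_{Y^*}$. It remains to sum over $\lambda$. For the first estimate we use almost orthogonality, and for the third we use Schur's test again. For the other two we use the positive powers of $\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Jeans}}\label{SS:Instability}
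Now $m^2<0$, and $b$ is arbitrary. We follow the bootstrap scheme of Guo and Strauss \cite{GS}.

\subsubsection{The linear flow}
By \eqref{E:Roots}, $\omega_+^2\ge0$. For $0<k^2<-m^2$ we have $\omega_-^2<0$, so $\bL(\xi)$ has the simple positive eigenvalue $(-\omega_-^2)^{1/2}$. For $k^2\ge-m^2$ the spectrum is imaginary. Let $\Lambda>0$ be the largest real part of an eigenvalue, taken over all $k\geq0$.

For $k^2\ge-2m^2$, the conserved form $\langle W,W\rangle_\xi$ is uniformly equivalent to the squared norm of the symbol of $\cD W$. For $k^2\le-2m^2$, the matrices $\bL(\xi)$ form a compact family when written in the variables $(kq_1,q_2,v)$. Therefore
\begin{equation}\label{E:Semigroup}
\|\cD e^{t\bL}W\|_{L^2}\lesssim e^{5\Lambda t/4}\|\cD W\|_{L^2}\qquad(t\ge0).
\end{equation}

Pick $k_0>0$ at which the positive eigenvalue exceeds $3\Lambda/4$. Pick $W_0\in\R^4$ with a non-zero component along the corresponding eigenvector. Let $g=g_0W_0$, where $g_0\not\equiv0$ is real, smooth, and compactly supported in the unit ball. Set $A(t)=\|\cD e^{t\bL}g\|_{L^2}$. Since $\hat g_0\neq0$ almost everywhere, the frequencies with $k$ near $k_0$ show that $e^{-3\Lambda t/4}A(t)\to\infty$. Hence there are times $T_i\to\infty$ at which this function attains its maximum over $[0,T_i]$. For a small $\epsilon_2>0$, put
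\[
\delta_i=\epsilon_2/A(T_i),\qquad y(t)=\epsilon_2e^{-3\Lambda(T_i-t)/4}.
\]
Then $\delta_iA(t)\le y(t)$ on $[0,T_i]$. In particular $\delta_i\to0$ and $T_i\lesssim|\log\delta_i|$.

\subsubsection{The nonlinear estimate}
Let $W$ solve \eqref{E:First} with $W(0)=\delta_ig$. Let $E^2$ be the sum, over spatial derivatives of $W$ of order at most $3$, of the energy in the proof of Lemma \ref{L:Morawetz} with $m^2$ replaced by $1$. For small $\bu$, $E$ is comparable to $\|\bu\|_{H^3}$. We have $\|q_2\|_{H^3}\lesssim\|\bu\|_{H^2}$, so the usual commutator estimates give
\[
\frac{dE}{dt}\lesssim E^2+\|\bu\|_{H^2}.
\]
By interpolation, there is an $\epsilon_3>0$ such that $dE/dt\le\frac12\Lambda E+C\|\bu\|_{L^2}$ as long as $E\le\epsilon_3$.

Suppose that $E\le\epsilon_3$ and $\|\bu\|_{L^2}\le2y$ on some $[0,T]\subset[0,T_i]$. Since $E(0)\lesssim y(0)$, Gronwall's inequality gives $E\le C_1y$. Then $\|F\|_{L^2}\lesssim y^2$, and \eqref{E:Semigroup} yields
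\[
\|\bu(t)-\delta_i\cD e^{t\bL}g\|_{L^2}\le C\int_0^te^{5\Lambda(t-t')/4}y(t')^2\,dt'\le C_2\,y(t)^2 .
\]
The constants do not depend on $i$ or $\epsilon_2$. If $C_1\epsilon_2<\epsilon_3$ and $C_2\epsilon_2\le1/2$, both assumptions are strictly improved. So the solution exists on $[0,T_i]$, and $\|\bu(T_i)\|_{L^2}\ge\epsilon_2/2$. Returning to the variables $\V$ completes the proof of Theorem \ref{T:Jeans}. \qed

\appendix
\section{Appendix}

Here we collect the calculus inequalities used above, together with two standard results from harmonic analysis.

\begin{lemma}\label{L:Holder}
On any time interval, $\|f\|_{LE}\le\|f\|_{LE^*}$, $\|f\|_{L^4L^\infty}\le\|f\|_Z$, and
\begin{gather}
\|f\|_{L^4L^2(A_R)}\le R^{1/4}\|f\|_X,\label{E:L4L2}\\
\|fg\|_{L^1L^1}\le\|f\|_{LE}\|g\|_{LE^*},\qquad \|f\|_Y^2\le\|f\|_X\|f\|_Z,\notag\\
\|fg\|_{LE^*}\le\|f\|_Z\|g\|_X,\qquad\|fg\|_{LE^*}\le\|f\|_Y\|g\|_Y,\qquad\|fg\|_{Y^*}\le\|f\|_Y\|g\|_{LE}.\notag
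\end{gather}
\end{lemma}

\begin{proof}
The first two inequalities are immediate. Inequality \eqref{E:L4L2} interpolates between $L^\infty L^2$ and $L^2L^2$. For the others, apply H\"older's inequality on each $A_R$ and sum over $R$, using \eqref{E:L4L2} where the $X$ norm appears.
\end{proof}

\begin{lemma}\label{L:Convolution}
Let $\Phi\ge0$ be radial with $\int\jx\Phi\,dx<\infty$. Convolution with $\Phi$ is bounded on $L^\infty L^2$, $LE$, $LE^*$, $Y$, $Y^*$, and $Z$. If $|\mathcal K|\le\Phi$, then $(\mathcal K*f)^\sharp\le\Phi*f^\sharp$. For a smooth multiplier, $[\fm(D)f]_d\lesssim\Phi*[f]_d$ with $\Phi=\jx^{-10}$.
\end{lemma}

\begin{proof}
The translate of $A_R$ by $y$ meets $A_{R'}$ only if $\langle y\rangle^{-1}\lesssim R'/R\lesssim\langle y\rangle$. The weights are powers of $R$ with exponents of size at most $3/4$. So translation by $y$ has norm $O(\langle y\rangle)$ on each space, and the first claim follows. For the second, note that $f^\sharp(x)$ is the $L^2$ norm of $O\mapsto f(Ox)$ on $SO(3)$, and apply Minkowski's inequality. For the third, note also that the commutator of $\Gamma$ with a smooth multiplier is a smooth multiplier.
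\end{proof}

\begin{lemma}\label{L:Moser}
Let $N\ge10$. Pointwise, $|\Gamma^\alpha f|\lesssim[f]_{|\alpha|+2}$ and
\[
[fg]_N\lesssim[f]_{N-3}[g]_N+[f]_N[g]_{N-3}.
\]
Suppose that $\Psi$ is smooth near $0$ and vanishes there to order $j\ge1$. If $[f]_{N-3}$ is uniformly small, then
\[
[\Psi(f)]_d\lesssim[f]_{N-3}^{\,j-1}[f]_d\qquad(d\le N).
\]
\end{lemma}

\begin{proof}
The first inequality is the Sobolev inequality on $S^2$. For the others, use the Leibniz and chain rules. In each resulting product, all factors but one carry at most $N/2\le N-5$ vectorfields. We bound these factors by the first inequality, and the remaining one in $L^2(S^2)$.
\end{proof}

\begin{lemma}\label{L:Corput}
Let $\omega$ be smooth and real on a bounded interval $J$, with $|\omega''|\ge\theta_0>0$. Let $\psi\in C^1(J)$. Then
\[
\Big\|\int_Je^{i(y\xi+t\omega(\xi))}\psi(\xi)\hat g(\xi)\,d\xi\Big\|_{L^4_tL^\infty_y}\le C\theta_0^{-1/4}\big(\|\psi\|_{L^\infty}+\|\psi'\|_{L^1}\big)\|g\|_{L^2(\R)},
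\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
By van der Corput's lemma \cite[Chapter VIII]{Ste}, the kernel of $TT^*$ is bounded by $C(\theta_0|t|)^{-1/2}(\|\psi\|_{L^\infty}+\|\psi'\|_{L^1})^2$. Convolution with $|t|^{-1/2}$ maps $L^{4/3}(\R)$ to $L^4(\R)$.
\end{proof}

\begin{lemma}[Christ and Kiselev \cite{CK}]\label{L:CK}
Let $\mathcal B_1,\mathcal B_2$ be Banach spaces, let $\mathcal K(t,t')$ be a strongly continuous family of bounded operators from $\mathcal B_1$ to $\mathcal B_2$, and let $1\le p<p_1\le\infty$. Suppose that $G\mapsto\int_I\mathcal K(t,t')G(t')\,dt'$ maps $L^p(I,\mathcal B_1)$ to $L^{p_1}(I,\mathcal B_2)$ with norm $C_0$. Then the operator obtained by restricting the integral to $t'<t$ has norm at most $C(p,p_1)C_0$.
\end{lemma}

\end{document}
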